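# Perpetual motion of a mobile impurity in a one-dimensional quantum gas beyond the critical momentum

Claude

*Autonomous unpublished manuscript*

**Abstract.** An impurity is injected with momentum $p_0$ into a one-dimensional Fermi sea or Tonks–Girardeau gas. For unequal masses, perpetual motion has been proved only below a critical momentum $q_0$. We remove this restriction at weak coupling $g$. For every $p_0$ apart from the critical and sonic values, and for interactions of either sign, we prove that the momentum distribution in the infinite gas approaches the solution of the Boltzmann equation as $g\to0$, uniformly over all times. The momentum freezes after a finite cascade of collisions, and the motion is ballistic for every such $p_0\neq0$. Below $q_0$ we also improve the known $O(g)$ bound on the momentum loss to $O(g^2)$, for all times and particle numbers.

## I. Introduction

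An impurity in a one-dimensional quantum gas at zero temperature need not come to rest. This was predicted in [1], found numerically in [2], and recently observed [3]. Lychkovskiy [4] proved it for a host of free fermions and then extended the argument to general fluids [5]. His bounds require the initial momentum $p_0$ to lie below a critical value $q_0$. They are explicit for repulsive potentials, and then bound the momentum loss by a term linear in the coupling $g$. Above $q_0$ real collisions are allowed, and these bounds give no information.

Two other approaches reach beyond $q_0$. For equal masses and contact repulsion, the Bethe ansatz gives the final velocity [6] and the time dependence [7]. For unequal masses, Burovski, Cheianov, Gamayun and Lychkovskiy [8, 9] computed the final momentum from a Boltzmann equation, which Gamayun obtained by resumming Keldysh diagrams [10]. That derivation does not bound the omitted terms, and the regime stated in [8] requires $g^2\ln N\ll1$ for $N$ host particles. Even a proof on the kinetic scale $t\sim g^{-2}$ would leave perpetual motion open, because a friction of higher order could stop the impurity later.

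We prove that the prediction of [8, 9] holds in the infinite gas, uniformly for $0\le t<\infty$. The limiting formulas are due to those authors. The new results are the control of the exact dynamics for all times and the proof of perpetual motion above $q_0$. We also sharpen the bound of [4] in its own range.

Related rigorous work derives Boltzmann equations on the kinetic scale for a random potential [11] and for a phonon field [12]. We borrow from it the idea of an expansion whose length grows as $g\to0$. For later times we use Cook's method with a velocity bound from the conservation laws, an idea familiar from Compton scattering [13]. Markov approximations valid for all times are known for finite-level systems in a thermal bath [14]. Here the bath is at zero temperature, and the final state remembers $p_0$.

Section II defines the model. Section III states and discusses the results, and Sec. IV contains concluding remarks. The proofs are in the Appendix.

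## II. Setup

We set $\hbar=k_{\rm F}=m_{\rm h}=1$ and write $m=m_{\rm i}/m_{\rm h}$. The impurity interacts with each fermion through the potential $gU$, with $g>0$. Here $U$ is a real measure with compact support and total variation one. It may have either sign, and $U=\pm\delta$ is included. Put
$$u(q)=\frac1{2\pi}\int e^{-iqy}\,U(dy).$$

The infinite gas is described by the Fock space of particles $a_k$, $|k|>1$, and holes $b_h$, $|h|<1$. Its vacuum $\Omega$ is the Fermi sea. With $\epsilon(k)=|k^2-1|/2$, the energy and momentum of the host are
$$H_{\rm h}=\int\epsilon(k)a_k^\dagger a_k\,dk+\int\epsilon(h)b_h^\dagger b_h\,dh,\qquad P_{\rm h}=\int k\,a_k^\dagger a_k\,dk-\int h\,b_h^\dagger b_h\,dh .$$
In the frame of the impurity, at total momentum $p_0$, the impurity momentum is $\hat p=p_0-P_{\rm h}$ and
$$H=H_0+gV,\qquad H_0=\frac{\hat p^2}{2m}+H_{\rm h},\qquad V=\int U(dy):\!\psi^\dagger(y)\psi(y)\!:\,. \tag{1}$$
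Here $\psi$ is the fermion field, and normal ordering removes the constant mean-field energy. The sum is defined as a quadratic form (Lemma 1). We write $V=V_++V_-+V_0$, where
$$V_+=\int u(k-h)\,a_k^\dagger b_h^\dagger\,dk\,dh,\qquad V_-=V_+^\dagger,$$
and $V_0$ scatters an existing particle or hole.

The initial state is $\Omega$, and $\langle\cdot\rangle$ denotes the average in it. We put $\hat p_t=e^{iHt}\hat p\,e^{-iHt}$. On a ring of length $L$ with $N$ fermions, $N$ odd, integrals become sums and the holes have $|h|\le1$. This is the setting of [4].

## III. Momentum at long times

We begin with kinematics. Let
$$\alpha=\frac{m+1}{2m},\qquad \beta=\frac{m-1}{2m},\qquad v=\frac pm .$$
When an impurity of momentum $p$ creates a pair $(k,h)$, it loses the momentum $q=k-h$. The free energy changes by
$$\Delta_p(k,h)=q\,(h-v+\alpha q). \tag{2}$$
Energy is conserved if $h=v-\alpha q$ and $k=v+\beta q$. The allowed transfers therefore form the set
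$$\mathcal A(p)=\{q:\ |v-\alpha q|<1<|v+\beta q|\}.$$
This set is nonempty exactly when $|p|>q_0\equiv\min\{1,m\}$.

Let $\mathsf p_T$ be the Markov process which starts at $p_0$ and jumps from $p$ to $p-q$ with the golden-rule rate
$$\Gamma(p,dq)=2\pi\,\frac{|u(q)|^2}{|q|}\,\mathbf 1_{\mathcal A(p)}(q)\,dq . \tag{3}$$
Its distribution solves the Boltzmann equation of [8, 9], with $T=g^2t$. After finitely many jumps the process stops at a random value $\mathsf p_\infty\in(-q_0,q_0)$ (Lemma 2). We write $\mathbb E$ for its expectation.

**Theorem 1.** *Consider the infinite gas with $m\ne1$ and $|p_0|\notin\{q_0,m\}$. Let $f$ be continuous, with $|f(p)|\le C(1+|p|)$. Then*
$$\lim_{g\to0}\ \sup_{t\ge0}\ \big|\langle f(\hat p_t)\rangle-\mathbb E f(\mathsf p_{g^2t})\big|=0, \tag{4}$$
*and the same holds for $f(p)=p^2$. Moreover, the momentum freezes after the kinetic stage:*
$$\lim_{T\to\infty}\ \limsup_{g\to0}\ \sup_{t\ge T/g^2}\big\|\big[f(\hat p_t)-f(\hat p_{T/g^2})\big]\Omega\big\|=0 . \tag{5}$$

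The displacement of the impurity is $x_t=m^{-1}\int_0^t\hat p_s\,ds$.

**Corollary.** *Under the same assumptions, for $j=1,2$,*
$$\lim_{g\to0}\ \limsup_{t\to\infty}\Big|\big\langle (m x_t/t)^j\big\rangle-\mathbb E\,\mathsf p_\infty^{\,j}\Big|=0. \tag{6}$$
*In particular, if $p_0\ne0$, then $\liminf_{t\to\infty}\langle x_t^2\rangle/t^2>0$ for all sufficiently small $g$.*

Below $q_0$ there is also a quantitative bound, which holds at finite $N$ and allows equal masses.

**Theorem 2.** *There are absolute constants $c,C>0$ with the following property. Let $m>0$, $|p_0|<q_0$ and $g\le c\,(q_0-|p_0|)/q_0$. Then, in the infinite gas or on a ring with any odd $N\ge3$,*
$$\big\langle|\hat p_t-p_0|\big\rangle\le \frac{C\,m\,q_0\,g^2}{(q_0-|p_0|)^2}\qquad\text{for all }t. \tag{7}$$

For comparison, the explicit bound of [4] reads, in the thermodynamic limit,
$$p_0-p_\infty\le \frac{mg}{\pi(q_0-p_0)},\qquad U\ge0,\quad 0<p_0<q_0,$$
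where $p_\infty$ is the time-averaged momentum. The bound (7) gains a power of $g$, allows attraction, and needs no time average. The order $g^2$ was anticipated in [4] by a formal expansion, and is the order of the perturbative correction computed in [9].

As an example beyond the critical momentum, take $q_0<p_0<2m/(m+1)$. Then $\mathcal A(p_0)=(q_-,q_+)$, with
$$(q_-,q_+)=\begin{cases}\left(\dfrac{2(p_0-m)}{1+m},\ \dfrac{2(p_0-m)}{1-m}\right),&m<1,\\[3mm] \left(\dfrac{2(m-p_0)}{m-1},\ \dfrac{2(m+p_0)}{m+1}\right),&m>1.\end{cases} \tag{8}$$
The momentum $p_0-q$ lies in $(0,m)$ in the first case and in $(-1,0)$ in the second. Thus exactly one collision occurs. By (6), for every $U$ and small $g$, a light impurity drifts forward forever. A heavy one reverses its direction and drifts backward forever. For $U=\pm\delta$ the limiting momentum is the value found in [8, 9]:
$$\mathbb E\,\mathsf p_\infty=p_0-\frac{q_+-q_-}{\ln(q_+/q_-)} .$$

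## IV. Summary and concluding remarks

At weak coupling, a mass-imbalanced impurity keeps moving for every nonzero injection momentum other than the critical and sonic ones. Its final momentum is given by the Boltzmann cascade, and higher-order processes cannot change this value by a finite amount, however long one waits. The emitted particles and holes separate from the impurity, and what remains near it has too little energy to stop it. By the boson–fermion mapping [15], the results also apply to a Tonks–Girardeau host.

Theorem 1 concerns the infinite gas, where emitted excitations never return around a ring. It gives no rate of convergence, and the required smallness of $g$ depends on $p_0$, $m$ and $U$. It confines all late-time values of $\langle\hat p_t\rangle$ to a window that shrinks with $g$, but does not assert a limit at fixed $g$. The condition $m\neq1$ is essential: at equal masses the hole travels with the impurity, and the Bethe ansatz gives a different answer [6, 8]. Finally, for strong repulsion the bound of [4] can apply where (7) does not.

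## Appendix

Put $E_0=p_0^2/2m$, $\Lambda=1+H_0$ and $\|\Psi\|_\pm=\|\Lambda^{\pm1/2}\Psi\|$. We write $H(Q)$ for the operator (1) at total momentum $Q$. Let $K(Q)=H(Q)-Q^2/2m$, and let $K_0(Q)$ be its value at $g=0$. A state is *neutral* if it has equal numbers of particles and holes. Integrals over $k$ and $h$ run over $|h|<1<|k|$.

### 1. Energy bounds

**Lemma 1.** *(i) In a normalized state with mean host energy $\mathcal E$, the mean of $V$ is at most $C_0(\mathcal E+\sqrt{\mathcal E})$ in modulus, where $C_0$ is an absolute constant. On the ring the state is assumed neutral.*

*(ii) On neutral states, $K_0(Q)\ge(q_0-|Q|)\,|P_{\rm h}|/m$ for $|Q|<q_0$.*

*Proof.* (i) It suffices to treat $U=\delta$. Split $\psi=\psi_<+\psi_>$ at $|k|=3$. The operator $\psi_<$ is bounded, and $\|\psi_>\Psi\|^2\le C\mathcal E$ by the Cauchy–Schwarz inequality. Terms containing $\psi_>$ thus obey the claim.

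For the remaining term we follow [16]. Let $\gamma$ be the one-body density matrix, $\Pi$ the projection on the Fermi sea, and $\gamma'=\gamma-\Pi$. From $\gamma^2\le\gamma$ one gets $\gamma'^2\le\Pi^\perp\gamma'\Pi^\perp-\Pi\gamma'\Pi$. Hence
$$\iint[\epsilon(k)+\epsilon(k')]\,|\gamma'(k,k')|^2\,dk\,dk'\le2\mathcal E,$$
where both momenta now run over the whole line. Since $[\epsilon(k)+\epsilon(k')]^{-1}$ is integrable on $[-3,3]^2$, the Cauchy–Schwarz inequality bounds the remaining term by $C\sqrt{\mathcal E}$.

On the ring, use $\epsilon(k)=|k^2-(1+\pi/L)^2|/2$. This gives the same $H_{\rm h}$ on neutral states, and the corresponding sums are bounded uniformly in $N$.

(ii) This is the lemma of [4], in the two-sided form of [5]. Let $e(q)=s-s^2/2$ with $s={\rm dist}(q,2\mathbb Z)$. A pair of momentum $q$ has energy at least $e(q)$, and $e$ is subadditive. Thus $H_{\rm h}\ge e(P_{\rm h})$. Considering $|x|\le2$ and $|x|\ge2$ separately gives $e(x)+x^2/2m\ge q_0|x|/m$. Finally, $K_0(Q)=H_{\rm h}+P_{\rm h}^2/2m-QP_{\rm h}/m$. ∎

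*Proof of Theorem 2.* Let $\delta=q_0-|p_0|$. Let $\mathcal E_*$ and $\mathcal E$ be the means of $K_0(p_0)$ and $H_{\rm h}$ at time $t$. By (ii),
$$H_{\rm h}\le K_0+|p_0||P_{\rm h}|/m\le (q_0/\delta)K_0 .$$
The conserved mean of $K_0+gV$ is zero, so (i) gives $\mathcal E_*\le C_0g(\mathcal E+\sqrt{\mathcal E})$. If $C_0gq_0/\delta\le1/2$, these inequalities imply $\mathcal E_*\le4C_0^2g^2q_0/\delta$. Applying (ii) once more gives (7). ∎

From now on the gas is infinite, $m\neq1$, and $g$ is small. By (i), $1+H$ and $\Lambda$ are comparable, so $e^{-iHt}$ is uniformly bounded in the norms $\|\cdot\|_\pm$. Also $H\to H_0$ in the norm resolvent sense.

It follows that, uniformly in $t$, the mean of $H_0$ tends to $E_0$ and the mean of $\varphi(H_0)$ tends to $\varphi(E_0)$ for each $\varphi\in C_c(\mathbb R)$. Choose $0\le\varphi(x)\le x$ on $x\geq0$, with $\varphi(E_0)=E_0$ and $\varphi=0$ beyond $E_0+1$. We find that the mean of $H_0\mathbf 1(H_0>E_0+1)$ tends to zero uniformly in $t$. **It therefore suffices to prove Theorem 1 for $f\in C_c^\infty$.**

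### 2. The jump process and the self-energy

Define
$$d_0(p)=\min\{1,\big||v|-1\big|\},\qquad d=d_0+g,\qquad w_0=d_0^{-1/2},\qquad w=d^{-1/2},\qquad c_0=\frac1{4\alpha}.$$
Both $k$ and $h$ lie within $|q|$ of the Fermi point ${\rm sgn}\,q$. With $v'=(p-q)/m$, it follows that
$$|q|\le c_0d_0(p)\ \Longrightarrow\ |k-v'|,\ |h-v'|\ge \tfrac12d_0(p),\quad \tfrac12\le\frac{d_0(p-q)}{d_0(p)}\le\tfrac32 . \tag{A1}$$
On shell $k-v'=\alpha q$, so every $q\in\mathcal A(p)$ satisfies $|q|>c_0d_0(p)$. For any fixed $k_*$ and $0<s\le2$ we also have
$$\int_{s\le|q|\le k_*}w_0(p-q)\,\frac{dq}{|q|}\le Cs^{-1/2}. \tag{A2}$$
This follows by scaling from $\sup_a\int_{|q|\ge1}|q|^{-1}|q-a|^{-1/2}dq<\infty$.

**Lemma 2.** *Almost surely, $\mathsf p_T$ makes finitely many jumps and stops in $(-q_0,q_0)$.*

*Proof.* Each jump lowers $|p|$. By (A2), $\int\Gamma(p,dq)\,w_0(p-q)\le Cw_0(p)$. The probability of at least $n$ jumps before time $T$ is thus at most $w_0(p_0)(CT)^n/n!$.

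The function $u$ is entire and not identically zero, so the total rate is positive for $|p|>q_0$. On the compact set $2m/(m+1)\le|p|\le|p_0|$, jumps that lower $|p|$ by at least some fixed amount occur at a rate bounded below. The process therefore leaves this set. By (8), at most one further jump follows. The points $\pm q_0$ and $\pm m$ are almost surely avoided, since each jump has a density. ∎

Define the self-energy by
$$\Sigma(p)=-\int\frac{|u(q)|^2\,dk\,dh}{\Delta_p(k,h)-i0}.$$
Then $-2\,{\rm Im}\,\Sigma(p)$ is the total rate in (3). At fixed $q$, the hole momentum runs over an interval $I_q$ of length $\min\{|q|,2\}$. For ${\rm Im}\,y>0$,
$$\int_{I_q}\frac{dh}{\Delta_p-y}=\frac1q\big[\ln(B_+-y)-\ln(B_--y)\big], \tag{A3}$$
where $B_\pm$ are the values of $\Delta_p$ at the ends of $I_q$. The functions $B_\pm/q$ are piecewise affine in $q$, with slopes $\alpha$ or $-\beta$. Both slopes are nonzero because $m\ne1$.

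For $0<q<2$ one has $B_+=q(1-v+\alpha q)$ and $B_-=q(1-v-\beta q)$. At $y=i0$, the bracket in (A3) then depends only on $s=q/(1-v)$. It is $O(s)$ for small $s$, equals a constant plus $O(1/s)$ for large $|s|$, and has integrable singularities in between. Negative $q$ is treated in the same way, and $|q|>2$ gives a bounded contribution. Hence, for bounded $p$,
$$\Sigma(p)={\rm const}\int_{d_0(p)}^1|u(q)|^2\,\frac{dq}q+O(1). \tag{A4}$$

Fix $k_*\ge2m+2$ so large that $H_0\ge2E_0+4$ whenever $|\hat p|\ge k_*$ or a particle with $|k|\ge k_*-1$ is present. Put
$$\Sigma_g(p)=\Sigma(p)\,\mathbf 1\big(d_0(p)\ge g,\ |p|\le k_*\big).$$
By (A4), $|\Sigma_g|\le C|\ln g|$. If $d_0(p)\ge2g$, the oscillation of $\Sigma_g(p-q)$ over $|q|\le c_0d_0(p)$ is bounded by a constant.

### 3. The limiting amplitudes

For $n$ ordered pairs, put
$$q_j=k_j-h_j,\qquad p_j=p_{j-1}-q_j,\qquad v_j=p_j/m,$$
$$E_j=E_{j-1}+\Delta_{p_{j-1}}(k_j,h_j),\qquad \omega_j=(E_j-E_0)/g^2 .$$
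In the variables $(q,\omega)$,
$$h_j=v_{j-1}-\alpha q_j+g^2\,\frac{\omega_j-\omega_{j-1}}{q_j},\qquad \prod_j dk_j\,dh_j=g^{2n}d\nu_n,\qquad d\nu_n=\prod_j\frac{dq_j\,d\omega_j}{|q_j|}.$$
A kernel $F$ defines the vector $\int F\,a^\dagger_{k_n}b^\dagger_{h_n}\cdots a^\dagger_{k_1}b^\dagger_{h_1}\Omega$, whose norm is at most $n!\|F\|$. For $\phi\in L^2(\nu_n)$, let $J_g\phi$ be the vector with kernel $g^{-n}\phi$, restricted to $|h_j|<1<|k_j|$. Thus $\|J_g\phi\|\le n!\|\phi\|$.

Let $\mathcal K_n\subset L^2(\nu_n)$ consist of the functions supported where $q_j\in\mathcal A(p_{j-1})$ for all $j$. Put $\mathcal K_0=\mathbb C$ and $\mathcal K=\bigoplus_n\mathcal K_n$.

**Lemma 3.** *If $\phi\in\mathcal K_n$, then $\|J_g\phi\|\to\|\phi\|$ as $g\to0$.*

*Proof.* By density, we may take $\phi$ bounded and compactly supported in the open allowed set. For small $g$, the direct term in $\|J_g\phi\|^2$ is then $\|\phi\|^2$. Every other term is the overlap of the kernel with a copy in which particles or holes are permuted. By dominated convergence in $(q,\omega)$, it vanishes in the limit provided that, for almost every $q$, the permuted on-shell configuration is off shell.

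The on-shell conditions are the linear equations $\alpha k_j+\beta h_j=v_{j-1}$. Suppose the first permuted condition, $\alpha k_i+\beta h_l=v_0$, holds identically in $q$. If $i\ne l$, the coefficient of $q_{\max(i,l)}$ is $\pm\alpha\beta\neq0$, which is impossible. If $i=l$, the condition reads $v_{i-1}=v_0$, so $i=1$. Repeating the argument shows that both permutations are trivial. Hence the exceptional $q$ lie in a proper affine subspace. ∎

With $\sigma_0=0$, $\sigma_{n+1}=T$ and $\omega_0=0$, define $\phi(T)\in\mathcal K$ on the allowed set by
$$\phi_n(T)=(-i)^n\prod_{j=1}^nu(q_j)\int_{0<\sigma_1<\dots<\sigma_n<T}\ \prod_{j=0}^ne^{-i(\sigma_{j+1}-\sigma_j)(\omega_j+\Sigma(p_j))}\,d\sigma . \tag{A5}$$
By Plancherel's theorem in $\omega$, the measure $\int|\phi_n(T)|^2d\omega\,\prod_j dq_j/|q_j|$ is the probability of exactly the jumps $q_1,\dots,q_n$ before time $T$. Thus $\|\phi(T)\|=1$ by Lemma 2, and each $\phi_n(T)$ is norm continuous in $T$. For ${\rm Im}\,\zeta>0$,
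$$\hat\phi_n(\zeta)\equiv i\int_0^\infty e^{i\zeta T}\phi_n(T)\,dT=\frac1{\Sigma(p_0)-\zeta}\prod_{j=1}^n\frac{-u(q_j)}{\omega_j+\Sigma(p_j)-\zeta}. \tag{A6}$$

### 4. Estimates for one emission

We write $X\lesssim Y$ for $X\le g^{-o(1)}Y$. We shall need only $n\le C\ln|\ln g|$ pairs, and each one-step estimate loses only a fixed power of $|\ln g|$. Products of $n$ such losses, and factors $n!$, are therefore absorbed by $\lesssim$. Put
$$D_j=\frac1{|E_j-E_0|+g^2},\qquad d\mu_n=\prod_{j=1}^nD_j\,dk_j\,dh_j,\qquad W_a(v)=1+\frac1{|v-a|+g}.$$

Let $\kappa$ be one of $k_i,h_i$ with $i\le j$. As a function of $\kappa$, the energy $E_j$ is quadratic with leading coefficient $\alpha$ or $-\beta$. Also $|\partial_\kappa E_j|=|\kappa-v_j|$ and $E_j\ge\epsilon(\kappa)$. Hence
$$\int D_j\,d\kappa\lesssim g^{-1},\qquad \int\frac{D_j}{W_\kappa(v_j)}\,d\kappa\lesssim1. \tag{A7}$$
At fixed $q_i$, the energy $E_j$ is affine in $h_i$ with slope $q_i$. Using also $|I_q|\le|q|$, we get
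$$\int D_j\,dh_i\lesssim\frac1{|q_i|+g}\quad(|q_i|\le k_*),\qquad D_j\le \frac C{q_i^2}\quad(|q_i|>k_*). \tag{A8}$$
Finally, for $\rho\ge g$,
$$\int_{|q_j|<\rho}D_j\,dk_j\,dh_j\lesssim\frac\rho{d(p_{j-1})} . \tag{A9}$$
Indeed, if $\rho>c_0d_0(p_{j-1})$, this follows from (A8). Otherwise $h_j$ ranges over a set of length $2\rho$, and $|\partial_{k_j}E_j|\ge d_0/2$ by (A1).

**Lemma 4.** *For $\kappa\in\{k_1,h_1,\dots,k_n,h_n\}$ and $i<n$,*
$$\int\Big[\frac1{d(p_n)}+W_\kappa(v_n)\Big]d\mu_n\lesssim1,\qquad \mu_n\big(|q_{i+1}+\dots+q_n|<g^{1/2}\big)\lesssim g^{1/4}.$$

*Proof.* By (A8), for every fixed $a$,
$$\int D_j\,W_a(v_j)\,dk_j\,dh_j\lesssim W_a(v_{j-1}). \tag{A10}$$
The weight $1/d$ is comparable to $W_1+W_{-1}$, and $d_0(p_0)>0$. Iterating (A10) gives $\int d\mu_n/d(p_n)\lesssim1$.

Let $\kappa$ belong to pair $l$. Use (A10) with $a=\kappa$ for all $j>l$. It remains to show that
$$\int D_l\,W_\kappa(v_l)\,dk_l\,dh_l\lesssim1/d(p_{l-1}).$$
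Put $\ell=\kappa-v_l$ and $d_0=d_0(p_{l-1})$. If $d_0\le g$ or $|\ell|\ge c_0|\beta|d_0$, then $W_\kappa\le C/d$, which suffices.

In the remaining region, $|q_l|>c_0d_0$ by (A1). In the coordinates $(q_l,\ell)$, the energy change (2) is $q_l\ell-\alpha q_l^2$ if $\kappa$ is a particle, and $q_l\ell+\beta q_l^2$ if it is a hole. Its $q_l$ derivative has modulus at least $c_0|\beta|d_0$. The $q_l$ integral of $D_l$ is thus $\lesssim1/d_0$, and the $\ell$ integral of $W_\kappa$ is logarithmic.

For the last claim, fix the first $n-1$ pairs. Then $q_n$ lies in an interval of length $2g^{1/2}$. Use (A8) for $|q_n|\ge g^{1/4}$ and (A9) for $|q_n|<g^{1/4}$. The last pair contributes $\lesssim g^{1/4}/d(p_{n-1})$, which is integrated by the first claim. ∎

We also need one estimate without logarithms. Fix $\zeta$ with $M={\rm Im}\,\zeta\ge1$, and put $z=E_0+g^2\zeta$. For numbers $0\le\lambda_j\le g^{2/3}$, let
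$$R_j=\big[H_0+g^2\Sigma_g(\hat p)-z-i\lambda_j\big]^{-1},\qquad M_j=M+\lambda_j/g^2 .$$
On $j$-pair states, $R_j$ is multiplication by a function satisfying $|R_j|\le C|\ln g|\,D_j$.

**Lemma 5.** *There is a constant $C_1$, independent of $\zeta$ and $j$, such that for small $g$ and all values of the earlier pairs,*
$$g^2\int|u(q_j)R_j|^2\,w(p_j)\,dk_j\,dh_j\le\frac{C_1}{M_j}\,w(p_{j-1}). \tag{A11}$$
*The region $|q_j|>k_*$ contributes $O(g^2)$. If $g\le\rho\le c_0d_0(p_{j-1})$, the region $|q_j|<\rho$ contributes at most $Cw(p_{j-1})\rho/d_0(p_{j-1})$.*

*Proof.* For $|q_j|>k_*$, use $|R_j|\le C/q_j^2$. At fixed $q_j$, the self-energy in $R_j$ is constant and has nonpositive imaginary part. Therefore
$$g^2M_j\int|R_j|^2dh_j\le\min\{\pi/|q_j|,\ |q_j|/g^2\}.$$
This settles the region $|q_j|\le g$. Together with (A2), it also settles $\max\{g,c_0d_0\}\le|q_j|\le k_*$.

In the region $|q_j|<\rho$, with $g\le\rho\le c_0d_0$, the oscillation of $\Sigma_g$ is bounded. Its real part may thus be replaced by a constant, at the cost of a constant factor in $|R_j|$. Integrating first over $k_j$ and using (A1) gives $g^2M_j\int|R_j|^2dk_j\le C/d_0$. The hole ranges over a set of length $2\rho$. Taking $\rho=c_0d_0$ completes (A11). ∎

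### 5. The kinetic time scale

Put $\mathsf H=(H-E_0)/g^2$.

**Proposition.** *For every $T\ge0$ and every $\phi'\in\mathcal K$ with finitely many nonzero components,*
$$\lim_{g\to0}\big\|e^{-iT\mathsf H}\Omega-J_g\phi'\big\|=\|\phi(T)-\phi'\|. \tag{A12}$$
*Along any sequence $g\to0$, the functions $T\mapsto e^{-iT\mathsf H}\Omega$ are equicontinuous.*

*Proof.* We approximate the resolvent. Fix $\zeta$ with $M\ge\max\{1,e^4C_1\}$, and a large integer $n_0$. Put $\lambda_n=0$ for $n\le n_0$. For $n>n_0$ put
$$\lambda_n=g^2e^{\tau_n},\qquad \tau_n=n_0\,(4/3)^{n-n_0-1}.$$
This artificial damping will terminate the expansion. Let $n_*$ be the first $n>n_0$ with $\tau_n\ge|\ln g|$. For small $g$ we have $n_*\le C\ln|\ln g|$, and $\lambda_n\le g^{2/3}$ for $n\le n_*$. Define
$$\Phi_0=\Omega,\qquad \Phi_n=-gR_nV_+\Phi_{n-1}\quad(1\le n\le n_*),\qquad \Phi_{n_*+1}=0 .$$
The kernel of $\Phi_n$ is $F_n=\prod_{j=1}^n[-g\,u(q_j)R_j]$, and $|F_n|\lesssim g^n\prod_{j=1}^nD_j$. Direct substitution gives
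$$(H-z)\sum_n\Phi_n=g^2(\Sigma(p_0)-\zeta)\,\Omega+r, \tag{A13}$$
$$r=gV_+\Phi_{n_*}+\sum_{n=0}^{n_*}\Big[i\lambda_n\Phi_n+gV_0\Phi_n+gV_-\Phi_{n+1}-g^2\Sigma_g(\hat p)\Phi_n\Big].$$
We must show that $(H-z)^{-1}r$ is small. By Lemma 1, $\|(H-z)^{-1}r'\|\le Cg^{-2}\|r'\|_-$ for every $r'$.

*Step 1: the first $n_0$ terms.* Regard $\tilde F_n=g^nF_n$ as a function of $(q,\omega)$, extended by zero. For $n\le n_0$ it converges almost everywhere to $\tilde F_n^0=(\Sigma(p_0)-\zeta)\hat\phi_n(\zeta)$. We claim that
$$w(p_n)^{1/2}\tilde F_n\to w_0(p_n)^{1/2}\tilde F_n^0\quad\text{in }L^2(\nu_n). \tag{A14}$$
Given the pointwise convergence, it suffices to prove convergence of the norms.

Fix $p_{n-1}$ with $d_0(p_{n-1})>0$, and fix $\omega_{n-1}$. The integral (A11) over the last pair then converges to its limiting counterpart. Indeed, small and large $q_n$ contribute little by Lemma 5. For the other $q_n$, the $\omega_n$ integral converges and is dominated by $Cw_0(p_n)$. The bound (A11) and the claim for $n-1$ now allow us to pass to the limit in the remaining variables. This proves (A14) by induction.

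In particular, $\|\Phi_n-J_g\tilde F_n^0\|\to0$. Let $N_n=\|w(\hat p)^{1/2}\Phi_n\|$. By Lemma 3, (A14) and (A11),
$$\lim_{g\to0}N_{n_0}\le w_0(p_0)^{1/2}e^{-2n_0}.$$
Thus $N_{n_0}\le e^{-n_0}$ for large $n_0$ and small $g$. No factorial appears in this bound.

*Step 2: the tail.* Apply (A11) to the antisymmetric wave function of $\Phi_{n-1}$. Adding a particle and a hole costs a factor of at most $\sqrt n$ each, so
$$N_n\le n\,(C_1/M_n)^{1/2}N_{n-1}.$$
For large $n_0$ we have $n\sqrt{C_1}\le e^{\tau_n/6}$ for all $n>n_0$. Induction then gives $N_n\le e^{-4\tau_n/3}$. Consequently,
$$\sum_{n>n_0}\Big(1+\frac{\lambda_n}{g^2}\Big)\|\Phi_n\|\le Ce^{-n_0/3},\qquad \|\Phi_{n_*}\|\le Cg^{4/3}.$$
This controls the terms $i\lambda_n\Phi_n$. Since $\int|u|^2(1+\epsilon(k))^{-1}dk\,dh<\infty$, it also gives
$$\|gV_+\Phi_{n_*}\|_-+\|g^2\Sigma_g\Phi_{n_*}\|\lesssim g^{7/3}.$$

*Step 3: reabsorption of the last pair.* For $n<n_*$, the part of $gV_-\Phi_{n+1}$ which annihilates the last pair has kernel $g^2\tilde\Sigma F_n$, where
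$$\tilde\Sigma=-\int|u|^2R_{n+1}\,dk_{n+1}\,dh_{n+1}.$$
Both $|\tilde\Sigma|$ and $|\Sigma_g|$ are $\lesssim1$. By Lemma 4, the region where $|E_n-E_0|>g$ or $d(p_n)<g^{1/8}$ contributes $\lesssim g^{1/8}$ to $\|F_n\|^2$.

Outside that region, $\Sigma_g(p_n)=\Sigma(p_n)$ and $R_{n+1}=(\Delta_{p_n}-y_q)^{-1}$. Here $y_q$ depends on the last pair only through $q=q_{n+1}$, and
$${\rm Im}\,y_q\ge g^2,\qquad |y_q|\le\theta\equiv2g^{2/3}.$$
Put $\rho=g^{1/4}$. The transfers $|q|<\rho$ contribute $\lesssim g^{1/8}$ to $\tilde\Sigma$, by (A9). They contribute $O(g^{1/8})$ to $\Sigma$, since there $|\Delta_{p_n}|\ge|q|d_0/2$.

For $|q|>\rho$ use (A3). The difference $|\ln(B_\pm-y_q)-\ln(B_\pm-i0)|$ is at most $C\theta/|B_\pm|$ where $|B_\pm|\ge2\theta$. On the complementary set, of measure at most $C\theta/\rho$, it is at most $C(|\ln g|+|\ln|B_\pm||)$. Integration with $dq/|q|$ gives $\lesssim\theta/\rho^2=2g^{1/6}$. Altogether,
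$$g^2\|(\tilde\Sigma-\Sigma_g)F_n\|\lesssim g^{2+1/16}.$$

*Step 4: all other absorptions.* The remaining terms of $V_-\Phi_n$ have kernels bounded by $CG$, where
$$G=\int|F_n|\,dk_i\,dh_j,\qquad (i,j)\ne(n,n).$$
Let $l=\min(i,j)<n$. For any positive weight $W$, the Cauchy–Schwarz inequality and $g^2D_{j'}\le1$ give
$$\|G\|^2\lesssim g^4\,\Big(\sup\int\frac{D_lD_n}{W}\,dk_i\,dh_j\Big)\int W\,d\mu_n . \tag{A15}$$
The supremum is over the other variables. The same inequality holds after restricting those variables to any subset.

If $i\ne j$, let $\kappa$ be the integration variable with the larger index, and take $W=W_\kappa(v_n)$. The factor $D_l$ does not depend on $\kappa$. By (A7), the supremum is $\lesssim g^{-1}$. Lemma 4 then gives $\|G\|^2\lesssim g^3$.

If $i=j$, take $W=1$ and put $\bar q=q_{i+1}+\dots+q_n$. At fixed $q_i$, the difference $E_n-E_i$ does not depend on $h_i$. It is affine in $q_i$ with slope $\bar q/m$. Moreover,
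$$D_iD_n\le \frac{D_i+D_n}{|E_n-E_i|+g^2}.$$
On $|\bar q|\ge g^{1/2}$, (A8) therefore bounds the supremum by $\lesssim g^{-3/2}$. On $|\bar q|<g^{1/2}$ the supremum is $\lesssim g^{-2}$, and this set has $\mu_n$ measure $\lesssim g^{1/4}$. Thus $\|G\|^2\lesssim g^{9/4}$.

In both cases the contribution to $r$ has norm $\lesssim g^{2+1/8}$.

*Step 5: rescattering.* Each term $r'$ of $gV_0\Phi_n$ replaces one momentum $\kappa$ by a new momentum $\kappa'$. Its kernel is bounded by $CgG$, where now $G=\int|F_n|\,d\kappa$. By the Cauchy–Schwarz inequality, (A7) and Lemma 4,
$$\|G\|^2\lesssim g^2\Big(\sup\int\frac{D_n}{W_\kappa(v_n)}\,d\kappa\Big)\int W_\kappa(v_n)\,d\mu_n\lesssim g^2 .$$
This bound alone is borderline, but most of $r'$ lies off the energy shell. To use that fact, put $s=(H_0-E_0-ig)^{-1}r'$. The new energy $E'$ is quadratic in $\kappa'$ with leading coefficient $\alpha$ or $-\beta$, and $E'\ge\epsilon(\kappa')$. Hence
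$$\int\frac{(1+E')\,d\kappa'}{(E'-E_0)^2+g^2}\le Cg^{-3/2},$$
and so $\|s\|_+\lesssim g^{5/4}$. The identity
$$(H-z)^{-1}r'=s-(H-z)^{-1}\big(ig-g^2\zeta+gV\big)s$$
now gives $\|(H-z)^{-1}r'\|\le Cg^{-1}\|s\|_+\lesssim g^{1/4}$.

*Step 6: return to real time.* Equation (A13) and Steps 1–5 show that
$$\limsup_{g\to0}\Big\|(\mathsf H-\zeta)^{-1}\Omega-\sum_{n\le n_0}J_g\hat\phi_n(\zeta)\Big\|\le Ce^{-n_0/3}.$$
Let $n_0\to\infty$ and use Lemma 3. For every $\phi'$ as in the Proposition,
$$\big(J_g\phi',(\mathsf H-\zeta)^{-1}\Omega\big)\to\big(\phi',\hat\phi(\zeta)\big).$$
For $\phi'=1\in\mathcal K_0$, the limit is $(\Sigma(p_0)-\zeta)^{-1}$. This is the Stieltjes transform of a Cauchy distribution or a point mass. The spectral measures of $\mathsf H$ in $\Omega$ are therefore tight, which gives the equicontinuity.

The functions $T\mapsto(J_g\phi',e^{-iT\mathsf H}\Omega)$ are thus bounded and equicontinuous. Their Laplace transforms converge on a half-plane to that of $(\phi',\phi(T))$. By the Arzelà–Ascoli theorem and uniqueness of Laplace transforms, the functions themselves converge. Expanding the square in (A12) and using $\|\phi(T)\|=1$ completes the proof. ∎

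Since $f(\hat p)J_g\phi'=J_g(f(p_n)\phi')$, the Proposition and Lemma 3 give
$$\langle f(\hat p_{T/g^2})\rangle\to\mathbb Ef(\mathsf p_T),\quad\text{uniformly for bounded }T. \tag{A16}$$

### 6. All later times

We need a nonstationary phase estimate in which the phase is an operator.

**Lemma 6.** *Let $A(\kappa)$ be a smooth family of bounded self-adjoint operators. Let $\xi(\kappa)$ be a smooth vector function with compact support of measure at most $Cg^2$. On that support, assume $A'\ge c>0$ or $A'\le-c$, and assume $\|A^{(j)}\|\le C$ and $\|\xi^{(j)}\|\le Cg^{-2j}$ for $j\le9$. Then, for small $g$ and $t\ge g^{-2}$,*
$$\Big\|\int e^{-itA(\kappa)}\xi(\kappa)\,d\kappa\Big\|\le C'g^2(g^2t)^{-8}.$$

*Proof.* Suppose $A'\ge c$; in the other case reverse the sign of $s$ below. For $0\le s\le g^2$ put
$$A(\kappa,s)=\sum_{j=0}^8A^{(j)}(\kappa)\frac{(-is)^j}{j!},$$
and define $\xi(\kappa,s)$ in the same way. Then ${\rm Im}\,A(\kappa,s)\le-cs/2$, so $\|e^{-itA(\kappa,s)}\|\le e^{-cst/2}$. Applying $\partial_s+i\partial_\kappa$ to $A$ and to $\xi$ gives $O(s^8)$ and $O(s^8g^{-18})$, respectively.

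Let $I(s)=\int e^{-itA(\kappa,s)}\xi(\kappa,s)\,d\kappa$. The integral of a $\kappa$ derivative vanishes, so Duhamel's formula gives
$$\|I'(s)\|\le Cg^2s^8(t+g^{-18})\,e^{-cst/2}.$$
Also $\|I(g^2)\|\le Cg^2e^{-cg^2t/2}$. Integrating from $0$ to $g^2$ proves the claim. ∎

*Proof of Theorem 1.*

*Step 1: outgoing amplitudes.* If $|p_n|<q_0$, then $\Sigma(p_n)$ is real. The functions
$$\mathbf 1(|p_n|<q_0)\,e^{iT(\omega_n+\Sigma(p_n))}\phi_n(T)$$
converge in $\mathcal K$ as $T\to\infty$. Indeed, by (A5) and Plancherel's theorem, the squared distance between two of them is the probability that the process stops between the two times. By Lemma 2, the limit $\Theta$ has norm one, and
$$\big\|\phi(T)-e^{-iT(\omega_n+\Sigma(p_n))}\Theta\big\|\to0 .$$

Given $\varepsilon>0$, choose $\theta\in\mathcal K$ with $\|\Theta-\theta\|<\varepsilon$ and finitely many components. We take each component smooth and compactly supported in the open set where

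- $q_j\in\mathcal A(p_{j-1})$ for all $j$, and $|p_n|<q_0$;
- none of the on-shell momenta $k_j,h_j$ equals $v_n$.

The second condition removes only finitely many hyperplanes. Here we use $m\neq1$ again, since $h_n-v_n=-\beta q_n$ on shell.

Constants may now depend on $\theta$, but not on $g$, $t$ or $T$. For small $g$, the following holds on the support of $\theta$. All momenta $\kappa\in\{k_j,h_j\}$ are bounded and satisfy $\epsilon(\kappa)\ge\epsilon_0>0$ and $|\partial_\kappa E_n|\ge2c>0$. The momentum $p_n$ stays in a compact subset of $(-q_0,q_0)$.

*Step 2: slow response of the remainder.* Take $\chi\in C_c^\infty(-\delta,\delta)$ with $\chi(0)=1$. Take $\varphi\in C_c^\infty(-2\delta,2\delta)$ with $\varphi(x)=x$ on $(-\delta,\delta)$ and $|\varphi'|\le C$ independently of $\delta$.

We have $\partial_QK=-P_{\rm h}/m$, and $P_{\rm h}$ is bounded relative to $\Lambda^{1/2}$. Each $Q$ derivative of $(K(Q)-z')^{-1}$ is therefore bounded by a power of $1/|{\rm Im}\,z'|$, for bounded $z'$ and $Q$. By Lemma 1(i), it differs from its value at $g=0$ by $g$ times such a power. The Helffer–Sjöstrand formula [17] expresses a $C_c^\infty$ function of $K$ as an integral of resolvents, with a weight vanishing to all orders on the real axis. Hence all $Q$ derivatives of $\chi(K)$ and $\varphi(K)$ are uniformly bounded, and
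$$\partial_Q\varphi(K)=-\varphi'(K_0)P_{\rm h}/m+O(g).$$
By Lemma 1(ii), the first term has norm at most $C\delta/(q_0-|Q|)$ on neutral states. Fix $\delta$ so small that, for small $g$,
$$\|\partial_Q\varphi(K(Q))\|\le c \tag{A17}$$
on neutral states, for all relevant $Q=p_n$.

Let $\mathcal N$ count the excitations with $\epsilon\ge\epsilon_0$. For each $j$ and small $g$,
$$\|\Lambda^{1/2}(\mathcal N+1)^j\chi(K(Q))\|\le C_j . \tag{A18}$$
To see this, split $V$ into five parts which change $\mathcal N$ by $0,\pm1,\pm2$. Each part is form bounded by $C\Lambda$, and hence so is $(\mathcal N+1)^sV(\mathcal N+1)^{-s}$. The Neumann series then shows that
$$\Lambda^{1/2}(\mathcal N+1)^s(H(Q)+1)^{-1}(\mathcal N+1)^{-s}$$
is bounded. Since $\mathcal N+1\le C\Lambda$, each resolvent gains half a power of $\mathcal N+1$. Iteration gives (A18).

*Step 3: the comparison state.* Define
$$\Xi_n(t)=g^{-n}\theta_n\,e^{-it[E_n+K(p_n)]}\chi(K(p_n))\,\Omega,$$
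$$Y_\theta(t)=\sum_n\mathcal I_n\Xi_n(t),\qquad \mathcal I_n\Xi=\int a^\dagger_{k_n}b^\dagger_{h_n}\cdots a^\dagger_{k_1}b^\dagger_{h_1}\,\Xi\ \prod_j dk_j\,dh_j .$$
In this state the emitted pairs move freely, while the impurity and the rest of the gas evolve exactly.

The usual bound for creation operators gives $\|\mathcal I_n\Xi\|\le C\|(\mathcal N+1)^n\Xi\|_{L^2}$. The same holds in the norm $\|\cdot\|_+$, and for products of fewer creation operators. Together with (A18), this has two consequences. First, $\|Y_\theta(t)\|_+\le C$. Second, an error in $\Xi_n$ that is small in $L^2$ and obeys these moment bounds remains small after $\mathcal I_n$ is applied.

Put $t_1=T/g^2$ with $T\ge1$. We prove three facts:
$$\limsup_{T\to\infty}\,\limsup_{g\to0}\,\|e^{-iHt_1}\Omega-Y_\theta(t_1)\|\le\varepsilon, \tag{A19}$$
$$\lim_{g\to0}\,\sup_t\|f(\hat p)Y_\theta(t)-Y_{f\theta}(t)\|=0, \tag{A20}$$
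$$\sup_{t\ge t_1}\|e^{-iH(t-t_1)}Y_\theta(t_1)-Y_\theta(t)\|\le CT^{-1/2}. \tag{A21}$$
Here $f\theta$ has the components $f(p_n)\theta_n$.

For (A19), note that $\chi(K(Q))\Omega\to\Omega$ uniformly in $Q$. The Proposition, applied with an initial momentum $|Q|<q_0$, gives $e^{-it_1K(Q)}\Omega\to e^{-iT\Sigma(Q)}\Omega$. By dominated convergence,
$$\big\|Y_\theta(t_1)-e^{-iE_0t_1}J_g\big(e^{-iT(\omega_n+\Sigma(p_n))}\theta\big)\big\|\to0 .$$
Now use (A12) and Step 1.

For (A20), use $f(\hat p)\,\mathcal I_n=\mathcal I_n\,f(p_n-P_{\rm h})$. Theorem 2, applied with initial momentum $p_n$, shows that $[f(p_n-P_{\rm h})-f(p_n)]\,\Xi_n(t)\to0$ in $L^2$, uniformly in $t$.

*Step 4: Cook's estimate.* To prove (A21), compute
$$(H-i\partial_t)Y_\theta=g\sum_n[V,\mathcal I_n]\,\Xi_n .$$
The commutator of $V$ with $a^\dagger_\kappa$ or $b^\dagger_\kappa$ is, up to a constant, $\int U(dy)\,e^{\pm i\kappa y}\psi^\#(y)$. Here $\psi^\#$ is $\psi^\dagger$ or $\psi$. Move this field to the left of the remaining creation operators. Every resulting term contains
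$$X=\int e^{\pm i\kappa y}\,\Xi_n(t)\,d\kappa$$
for one momentum $\kappa$. It has one of two forms: $\psi^\#(y)\,\mathcal I'X$, or $\mathcal I'\int e^{\pm i\kappa'y}X\,d\kappa'$. In both, $\mathcal I'$ creates the remaining excitations.

In $\Xi_n$ we may replace $K$ in the exponent by $\varphi(K)$. Apply Lemma 6 with $A=E_n+\varphi(K(p_n))$, treating the two signs of $\partial_\kappa E_n$ separately. Its hypothesis on $A'$ follows from (A17). For fixed values of the other momenta, the support in $\kappa$ has measure $O(g^2)$, and each derivative of $\theta_n$ costs $g^{-2}$.

The set of other momenta for which this support is nonempty has measure $O(g^{2n-2})$. Indeed, thickening the support of $\theta_n$ by $g^2$ in the $\kappa$ direction gives a set of measure $O(g^{2n})$. Therefore
$$\|X\|_{L^2}\le Cg^{-n}\cdot g^2(g^2t)^{-8}\cdot g^{n-1}=Cg\,(g^2t)^{-8}.$$
The same count without the oscillation, combined with (A18), gives $\|\Lambda^{1/2}(\mathcal N+1)^jX\|_{L^2}\le C_jg$. Interpolating the powers of $\mathcal N$, we get
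$$\|\mathcal I'X\|\le Cg\,(g^2t)^{-4},\qquad \|\mathcal I'X\|_+\le Cg .$$
Terms of the second form obey the first of these bounds, since $\kappa'$ ranges over a bounded set.

For terms of the first form we use
$$\|\psi^\#(y)Z\|_-\le C\|Z\|^{1/2}\|Z\|_+^{1/2}.$$
To check this, split the field at a momentum $k'\ge3$. The low part has norm $O(\sqrt{k'})$. The high part of $\psi$ maps $Z$ to a vector of norm at most $C\|Z\|_+/\sqrt{k'}$. Optimizing in $k'$ gives the bound for $\psi$. For $\psi^\dagger$ it follows by duality from $\|\psi Z\|\le C\|Z\|_+$.

We conclude that
$$\|(H-i\partial_t)Y_\theta(t)\|_-\le Cg^2(g^2t)^{-2}.$$
The integral of the right side over $t\ge t_1$ is $C/T$. By Duhamel's formula, the difference in (A21) is therefore at most $C/T$ in the norm $\|\cdot\|_-$. It is bounded in the norm $\|\cdot\|_+$. The inequality $\|Z\|^2\le\|Z\|_-\|Z\|_+$ gives (A21).

*Step 5: conclusion.* Apply (A19) and (A21) to $\theta$, then (A20), and then (A21) to $f\theta$. For every $t\ge t_1$,
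$$\big\|f(\hat p_t)\Omega-e^{iHt_1}Y_{f\theta}(t_1)\big\|\le\varepsilon\|f\|_\infty+o(1).$$
The error $o(1)$ is uniform in $t$, and vanishes when first $g\to0$ and then $T\to\infty$. The second vector does not depend on $t$, and $\varepsilon$ is arbitrary. This proves (5).

Equation (4) follows from (A16) for $t\le T/g^2$. For $t\ge T/g^2$ it follows from (5), (A16) and $\mathbb Ef(\mathsf p_T)\to\mathbb Ef(\mathsf p_\infty)$. ∎

*Proof of the Corollary.* The norms $\|\hat p_s\Omega\|$ are bounded by energy conservation. By (5) with $f(p)=p$,
$$\lim_{T\to\infty}\,\limsup_{g\to0}\,\limsup_{t\to\infty}\big\|(mx_t/t-\hat p_{T/g^2})\,\Omega\big\|=0 .$$
Equation (4) with $f=p$ and $f=p^2$ now gives (6). If $|p_0|<q_0$, then $\mathsf p_\infty=p_0$. Otherwise $\mathsf p_\infty$ has a density. In both cases $\mathbb E\,\mathsf p_\infty^2>0$ for $p_0\ne0$. ∎
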